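\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\renewcommand{\thesection}{\Alph{section}}
\def\SCT{\mathcal{SCT}}
\def\DD{\mathcal D}
\def\BB{\mathcal B}
\def\NN{\mathcal N}
\def\EE{\mathcal E}
\def\GG{\mathcal G}
\def\R{\mathbf R}
\def\Z{\mathbf Z}
\def\eps{\varepsilon}
\title{On contact transformations\\ of atoroidal three-manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

The homotopy type of the group of contact transformations is known for a few families of three-manifolds, each time by a computation suited to the family. We prove here a finiteness theorem for this group which asks nothing of the contact structure except that it be tight and have convex boundary.

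Let $V$ be a compact, connected, oriented three-manifold with non-empty boundary, and let $\zeta$ be a germ of contact structure along $\partial V$ for which $\partial V$ is convex. We write $\SCT(V;\zeta)$ for the space of tight contact structures with this germ. The diffeomorphisms equal to the identity near the boundary form a group $\DD(V,\partial V)$, and those which preserve $\xi$ form a subgroup $\DD(V,\partial V;\xi)$. We call $V$ \emph{atoroidal} if it contains no incompressible torus, boundary-parallel or not. Examples are handlebodies, thickened surfaces of genus at least two, and all compact hyperbolic manifolds with convex boundary. A space has \emph{finite type} if it is weakly equivalent to a CW complex with finitely many cells in each dimension. Our main result is the following.

\begin{theorem}\label{t:main}
Let $V$ be irreducible and atoroidal, with non-empty boundary. For every germ $\zeta$ making the boundary convex, the space $\SCT(V;\zeta)$ has finite type.
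\end{theorem}

That this space has finitely many components is the relative form of the finiteness theorem of V.~Colin, E.~Giroux and K.~Honda \cite{CGH}. Theorem~\ref{t:main} extends it to families with any number of parameters. It implies a contact version of M.~Kontsevich's finiteness conjecture, whose smooth version was proved for irreducible manifolds by A.~Hatcher and D.~McCullough \cite{HM}.

\begin{corollary}\label{c:group}
For every $\xi\in\SCT(V;\zeta)$, the classifying space $B\DD(V,\partial V;\xi)$ has finite type. In particular, the contact mapping class group $\pi_0\DD(V,\partial V;\xi)$ is finitely presented. So is its subgroup of smoothly trivial classes.
\end{corollary}

Contact mapping class groups were determined for the bundles of contact elements of surfaces by Giroux \cite{Gi2}; see Giroux and P.~Massot \cite{GM} for the corrected and extended form of that work. For the full homotopy type, the basic result is the theorem of Y.~Eliashberg and N.~Mishachev on the ball \cite{EM}. From it, E.~Fern\'andez, J.~Mart\'inez-Aguinaga and F.~Presas \cite{FMP} derived the cases of standard handlebodies, of $S^1\times S^2$ and of Legendrian circle bundles with boundary. Fern\'andez and H.~Min \cite{FM} treated the exteriors of certain Legendrian cables and Seifert fibred links. These computations use surfaces whose dividing set can be controlled in families. For a general tight structure no such surface is available, and to our knowledge even the finite generation in Corollary~\ref{c:group} was unknown.

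\begin{corollary}\label{c:graph}
Let $N$ be a standard neighbourhood of a connected Legendrian graph in the standard contact sphere $S^3$, and suppose that its exterior is atoroidal. Then the component of the inclusion in the space of contact embeddings $N\to S^3$ has finite type.
\end{corollary}

The proof owes its starting point to \cite{CGH}. There, the edges of a triangulation are made Legendrian with the least possible twisting, and whatever twisting remains unbounded is shown to be carried by tori. A family cannot be minimized in this way. We show instead that, when the twisting is large, the ways of reducing it form a highly connected complex, whose simplices are systems of disjoint bypasses. This complex plays the part that the disc complex plays in D.~Bachman's index theory for surfaces \cite{Ba}. The passage between discrete complexes and spaces of embeddings follows S.~Galatius and O.~Randal-Williams \cite{GR}; microfibrations were brought into convex surface theory in \cite{FMP}. The final count with dihedral angles is in the manner of A.~Casson and M.~Lackenby \cite{La}.

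\begin{remark}
Some hypothesis on tori is needed in Theorem~\ref{t:main}, since the space $\SCT$ of a thickened torus can have infinitely many components. We expect the theorem to hold for closed atoroidal manifolds, but we do not prove it. Nor do we treat exteriors of non-trivial knots. The argument needs a cell decomposition without normal tori, and in these cases such tori appear around cycles of edges or along the boundary.
\end{remark}

\section{Convex surfaces and spaces of contact structures}

In this part we fix our tools and give a criterion for $\SCT$ to have finite type. Contact structures are positive and cooriented. Homotopy equivalences and contractibility are meant in the weak sense. When objects are prescribed near the boundary, a compact family of them is prescribed on a common neighbourhood.

A \emph{convex} surface $S$ has a \emph{homogeneous} neighbourhood $S\times\R$, in which $\xi=\ker(\beta+u\,dt)$ with $\beta$ and $u$ independent of $t$. Its \emph{dividing set} is $\Gamma=\{u=0\}$. A Legendrian circle in $S$ is \emph{standard} if it meets $\Gamma$ and has an annular neighbourhood foliated by Legendrian circles. A properly embedded surface which is to be made convex will always have standard boundary, and will be vertical near the boundary in a homogeneous collar. We use the following facts from \cite{Gi1,Gi3,Ho}.

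\begin{itemize}
\item[(C1)] Such a surface becomes convex after a small perturbation relative to the boundary. An isotopy inside a homogeneous neighbourhood then realizes any foliation divided by $\Gamma$. In a tight manifold, the dividing set of a sphere is connected and that of a disc consists of arcs.
\item[(C2)] Along a corner between two convex pieces of the boundary of a domain, the ends of the two dividing sets alternate. Rounding the corner joins each end to a neighbouring one. Seen from outside the domain, a curve arriving at a corner always turns to the same side. We round corners without further mention.
\item[(C3)] A \emph{bypass} is a convex half-disc with Legendrian boundary and a single dividing arc, attached transversally to a convex surface along an arc which meets $\Gamma$ at its two ends and at one other point. Pushing the surface across it, in an arbitrarily thin neighbourhood, gives a convex surface. The dividing set changes only in a disc around the attaching arc, where it consists of three arcs before and after. If a convex disc has at least two dividing arcs, every outermost one yields a bypass in any given neighbourhood of the disc.
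\end{itemize}

\begin{lemma}\label{l:winding}
Suppose that the dividing set of an annulus consists of two spanning arcs, both before and after the attachment of $j$ disjoint bypasses. Then the winding number of these arcs changes by at most $10j$.
\end{lemma}

\begin{proof}
Push the old dividing set slightly to its positive side. It then meets the new one only in $j$ discs, and we can arrange at most nine intersections in each. The winding numbers of two spanning arcs with $p$ intersections differ by at most $p+1$.
\end{proof}

The homotopy type of $\SCT(V;\zeta)$ depends only on the dividing set of $\zeta$, and does not change if the structures are prescribed on a whole compact homogeneous collar (compare \cite[Proposition~8]{Gi2}). For the ball, $\SCT$ is empty or contractible \cite{EM}.

On the smooth side, let $W$ be compact, connected, oriented and irreducible, with non-empty boundary. The components of $\DD(W,\partial W)$ are contractible, and there is only one if $W$ is a handlebody \cite{Ha1,Ha2}. The restriction fibration gives:

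\begin{itemize}
\item[(H)] If a properly embedded surface cuts $W$ into handlebodies, then its embeddings which are isotopic to the inclusion relative to the boundary form a contractible space.
\end{itemize}

Finite type passes to unions of components, to finite products, to realizations of semi-simplicial spaces, and from the base and fibre of a fibration to its total space. We also need:

\begin{itemize}
\item[(W)] A CW complex $X$ has finite type if, for every $k$, the inclusion of its $k$-skeleton factors up to homotopy through a space of finite type.
\end{itemize}

Indeed, $X$ then has finitely many components. Their fundamental groups are retracts of finitely presented groups, hence finitely presented. Their cohomology with local coefficients is, in each degree, a retract of a functor which commutes with direct limits. These properties characterize finite type \cite{Br,Wa}.

\medskip

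Let $X$ be a space and $K$ a simplicial complex, and suppose that each vertex $v$ is assigned an open set $X_v\subset X$. For a simplex $\sigma$ put $X_\sigma=\bigcap_{v\in\sigma}X_v$. For $x\in X$, let $K_x$ be the full subcomplex on the vertices $v$ with $x\in X_v$. In barycentric coordinates, set
$$Z=\bigl\{(x,y)\in X\times|K| \bigm| x\in X_v \text{ whenever } y_v\ge\tfrac12\max y\bigr\}.$$

\begin{lemma}\label{l:cover}
If every $K_x$ is $k$-connected, then $Z\to X$ is $(k+1)$-connected. If every $X_\sigma$ is contractible, then $Z\to|K|$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
The set $Z$ is open in the product over each finite subcomplex, so both projections are Serre microfibrations. The fibre over $x$ retracts onto $|K_x|$ by scaling the other coordinates to zero. The fibre over $y$ is one of the $X_\sigma$. Finally, a Serre microfibration with $k$-connected fibres is $(k+1)$-connected (\cite{We}, \cite[Proposition~2.6]{GR}).
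\end{proof}

Now give $W$ a convex boundary. Let $S\times J\subset W$ be a properly embedded product, where $J$ is an open interval and $S$ is a union of discs and annuli cutting $W$ into handlebodies. Suppose that all the curves $\partial S\times\{t\}$ are standard. A \emph{copy} of $S$ is an embedding isotopic, relative to the boundary, to some $S\times\{t\}$. A \emph{chain} is a tuple of disjoint copies which is isotopic in the same sense to $S\times\{t_0,\dots,t_j\}$, with $t_0<\dots<t_j$.

\begin{proposition}\label{p:cut}
Assume that Theorem~\ref{t:main} holds for the pieces obtained by cutting $W$ along a chain. Assume also that for every $k$ there are a simplicial complex $K$, whose simplices are chains, and a finite set $\GG$ of isotopy classes of arc systems in $S$, with the following property: for every $\xi\in\SCT(W;\zeta)$, the vertices of $K$ which are convex with dividing set in $\GG$ span a $k$-connected subcomplex. Then $\SCT(W;\zeta)$ has finite type.
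\end{proposition}

\begin{proof}
Fix $k$. Let $Y_j$ be the space of pairs consisting of a tight structure $\xi$ and a chain of $j+1$ copies, all convex with dividing set in $\GG$. Here the chains carry the $C^\infty$ topology. The $Y_j$ form a semi-simplicial space.

The space of all chains of $j+1$ copies is contractible by (H). The space $Y_j$ fibres over it by isotopy extension, since the motions of the standard curves $\partial S\times\{t\}$ extend to contact isotopies of $\zeta$. Thus $Y_j$ is equivalent to the space of those $\xi$ for which one fixed chain is convex with dividing sets in $\GG$.

There are finitely many choices for the classes of these dividing sets. For each choice we may prescribe the dividing sets themselves. Indeed, the arc systems in a class form a contractible space, and so do the curves dividing a given foliation. We may then prescribe the characteristic foliation. To see this, let the embedding of the chain vary again. Both spaces then fibre over $\SCT(W;\zeta)$ by Gray's theorem, and their fibres are equivalent by the parametric form of (C1) \cite[Lemmas~6 and~7]{Gi2}. Finally, the foliation determines the germ of $\xi$ along the chain up to a contractible choice. The space we are left with is a union of components of the product of the spaces $\SCT$ of the pieces. Hence each $Y_j$ has finite type, and so does the realization $\|Y_\bullet\|$.

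Apply Lemma~\ref{l:cover} to $X=\SCT(W;\zeta)$, where $X_v$ is the set of structures for which $v$ is convex with dividing set in $\GG$. The map $Z\to X$ is $(k+1)$-connected. It factors through $\|Y_\bullet\|$: use barycentric coordinates proportional to $\max(0,y_v-\frac12\max y)$. We conclude by~(W).
\end{proof}

\begin{corollary}\label{c:handle}
Theorem~\ref{t:main} holds for handlebodies.
\end{corollary}

\begin{proof}
Take for $S$ a complete system of meridian discs, each with boundary meeting the dividing set, and make the boundaries standard. Chains cut $W$ into balls. Let $\GG$ be the finite set of all arc systems with the required ends. Choose $k+2$ disjoint intervals $J_a\subset J$, and let $K$ be the join of the discrete sets of copies contained in the slabs $S\times J_a$. For every $\xi$, the convex copies span a join of $k+2$ non-empty sets, which is $k$-connected.
\end{proof}

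\section{Bands and complexes of bypasses}

In this part $(W,\xi)$ is a tight handlebody with convex boundary and dividing set $\Gamma$. A \emph{band} is a rectangle $[0,1]\times[0,q]\subset\partial W$ near which the characteristic foliation has equation $\sin(\pi y)\,dx=0$. The dividing set crosses it along $q$ \emph{rungs}, given by $y\in\frac12+\Z$. Its \emph{rulings} are the Legendrian arcs $\{x\}\times[0,q]$ with $0<x<1$.

Suppose that $\partial W$ carries finitely many disjoint bands. We denote by $\BB(W)$ the following simplicial complex. A vertex is a bypass in $W$ which meets $\partial W$ only in its attaching arc, this arc lying in a ruling. A simplex is a set of disjoint bypasses. The vertices are actual half-discs, not isotopy classes.

A rung is \emph{regular} if, on following $\Gamma$ from it in either direction, one first returns to the same band from the opposite side, two rungs higher or lower. The key to Theorem~\ref{t:main} is the following alternative.

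\begin{proposition}\label{p:ball}
For every $k\ge0$ there is a constant $C(k)$ with the following property. If $P$ is a tight ball with bands, then either $\BB(P)$ is $k$-connected or each band has at most $C(k)$ irregular rungs.
\end{proposition}

The proof rests on a parametric form of Honda's imbalance principle \cite{Ho}, which we prove at the end of this part.

\begin{lemma}\label{l:torus}
Let $W$ be a solid torus. Suppose that some meridian is the union of a ruling of a band with $q$ rungs and of an arc $\gamma$, which is transverse to $\Gamma$, meets the bands only at its ends, and satisfies
$$0<|\gamma\cap\Gamma|\le q-4 .$$
Then $\BB(W)$ is contractible.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:ball}]
Consider a band $s$ with $q\ge2$ rungs. The circle $\Gamma$ is cut into two arcs by the midpoints of the first and last rungs. Orient both arcs from the first rung to the last. Each intermediate rung then has a sign, according to the direction in which it is crossed. Let $w$ be the sum of these signs. We distinguish two cases, in terms of a constant $R=R(k)\ge4$ to be fixed in the first.

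\smallskip
\emph{First case: $|w|\le q-R$.} We show that the inclusion of any finite subcomplex $K\subset\BB(P)$ of dimension at most $k$ is null-homotopic.

Choose two small discs $D_\pm$ just to the right of $s$, centred on the prolongations of the first and last rungs. By Lemma~\ref{l:real} below, we can shrink $P$, keeping the bands and the bypasses of $K$, so that the circles $\partial D_\pm$ are standard. Let $A$ be the annulus $\partial P\setminus(D_+\cup D_-)$ and let $\lambda\subset A$ be the spanning arc running alongside $s$. The two dividing arcs of $A$ wind $w/2$ times relative to $\lambda$, up to sign and up to an error of at most~$2$.

Let $b$ be a simplex of $K$ or the empty set. Remove from $P$ a thin neighbourhood of the bypasses of $b$. The resulting ball is tight, so the annulus corresponding to $A$ still has two spanning dividing arcs. Push this annulus slightly inwards, keeping its boundary on standard circles parallel to $\partial D_\pm$. It cuts off from $P$ a solid torus $W_b\cong A\times[0,1]$, which contains the bands and the bypasses of $b$. This solid torus is an arbitrarily thin neighbourhood of $A\cup b$. Making the choices in order of decreasing dimension, we arrange that $W_b\subset W_{b'}$ whenever $b\subset b'$.

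A meridian of $W_b$ is formed by a ruling of $s$, two short arcs leading to $D_\pm$, and an arc on the inner annulus parallel to $\lambda$. Put this last arc in minimal position with respect to the dividing set. By Lemma~\ref{l:winding}, the meridian then meets the dividing set at most $|w|+20(k+1)+c$ times outside the ruling, where $c$ is an absolute constant. We may suppose this number positive. Set $R=20(k+1)+c+4$. By Lemma~\ref{l:torus}, every $\BB(W_b)$ is contractible.

The complexes $\BB(W_b)$ increase with $b$. Each contains the simplex $b$ and the non-empty complex $\BB(W_\varnothing)$. By induction on skeleta, the inclusion of $K$ is homotopic to a constant map with value in $\BB(W_\varnothing)$.

\smallskip
\emph{Second case: $|w|>q-R$.} Call a rung \emph{exceptional} if it is the first, the last, or of the minority sign. There are at most $R$ such rungs. The components of $\Gamma\setminus s$ are disjoint chords of the disc $\partial P\setminus s$. A chord between two non-exceptional rungs joins opposite sides of $s$. Hence at most $2R$ chords have both ends on the same side. The other chords preserve the order of the rungs, so each joins rungs at distance at most $4R$.

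Discard the rungs within distance $4R$ of an exceptional rung, and those joined to an exceptional rung by a chord. Their number is bounded in terms of $R$. A chord leaving a remaining rung $j$ returns on the opposite side to a rung $j'$, and all the rungs from $j$ to $j'$ have the same sign. Push the chord slightly upwards and close it up by a segment across $s$. We get a simple closed curve which separates the first rung from the last, and which meets $\Gamma$ in $|j-j'|$ points of the same sign. Each of our two oriented arcs crosses it algebraically once. So $|j-j'|=2$, and the rung $j$ is regular.
\end{proof}

Two preparations are needed for Lemma~\ref{l:torus}; both serve again in part~C. The first is a one-sided, relative form of Legendrian realization \cite{Gi1,Ho}.

\begin{lemma}\label{l:real}
Let $E\subset W$ be a compact set which meets $\partial W$ only in the interior of the bands. Let $c\subset\partial W$ be a multicurve, disjoint from the bands and transverse to $\Gamma$, all of whose components meet $\Gamma$. There are a homogeneous collar $\partial W\times[0,\infty)$ and a function $f\ge0$ on $\partial W$, zero near the bands, such that:
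\begin{itemize}
\item the region $\{t<f\}$ misses $E$;
\item after a small isotopy of $c$ through curves transverse to $\Gamma$, the curve lying above $c$ on the graph of $f$ is standard.
\end{itemize}
If an arc of $c$ is a ruling of a rectangle foliated like a band, and its component meets $\Gamma$ elsewhere, then this arc need not be moved and $f$ is constant along it.
\end{lemma}

\begin{proof}
Take any homogeneous collar and multiply the Hamiltonian of $\partial_t$ by a cut-off function of $t$. The new contact field is the sum of a multiple of $\partial_t$ and a multiple of a field directing the characteristic foliations of the levels. The boundary of a band consists of leaves and singular points, so the new flow preserves the part of the collar above the bands. We obtain in this way a homogeneous collar so thin that $E$ meets it only above the bands.

In this collar, $\xi=\ker(\beta+u\,dt)$. Thicken each component of $c$ to an annulus of parallel circles, and make the circles tangent to the characteristic foliation near $\Gamma$. The form $\beta/u$ is then smooth along them. The area form $d(\beta/u)$ has infinite mass near every point of $\Gamma$. We can therefore cancel the integrals of $\beta/u$ by a modification near a single crossing with $\Gamma$: move the annulus sideways to adjust the integral on the middle circle, and change its width to adjust it on the nearby ones. Now choose $f>0$ on these annuli with $df=-\beta/u$ along the circles, and cut $f$ off. The graph carries the form $\beta+u\,df$, which vanishes on the circles.
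\end{proof}

The graph is convex with the same dividing set as $\partial W$. When we \emph{shrink} $W$, we replace it by the domain bounded by this graph.

\begin{lemma}\label{l:discs}
Let $K\subset\BB(W)$ be a finite subcomplex of dimension less than $d$. Let $c^0,\dots,c^d$ be disjoint parallel standard multicurves which miss the bands, each bounding a system of discs that cuts $W$ into balls. There exist a map $\pi\colon|K|\to|K|$ homotopic to the identity, a subdivision of the cone $CK$, and for each vertex $p$ of this subdivision a convex disc system $F_p$ bounded by one of the $c^j$, such that:
\begin{itemize}
\item adjacent vertices have disjoint systems;
\item if $y\in|K|$ lies in the closed star of $p$, then $F_p$ misses the bypasses of the smallest simplex containing $\pi(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X$ be the space of systems of disjoint discs bounded by $c^0\cup\dots\cup c^d$. For a simplex $b$ of $K$, let $X_b$ be the open subspace of systems which miss $b$. By (H) and irreducibility, $X$ is contractible. So is $X_b$, because the complement of a thin neighbourhood of the half-discs of $b$ is isotopic to $W$ relative to the curves $c^j$.

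By induction on the skeleta of the barycentric subdivision, construct $\phi\colon|K|\to X$ sending each simplex $b_0\subset\dots\subset b_r$ into $X_{b_0}$. Then $\phi(y)$ misses the bypass $v$ whenever $y_v=\max y$. By compactness, there is $\eps>0$ such that it does so whenever $y_v\ge(1-\eps)\max y$. Let $\pi(y)$ have coordinates proportional to $\max(0,y_v-(1-\eps)\max y)$.

Extend $\phi$ to $CK$. Take a very fine subdivision of $CK$ and subdivide it barycentrically. If $p$ is the barycentre of a $j$-simplex, let $F_p$ be a small convex perturbation of the part of $\phi(p)$ bounded by $c^j$. Adjacent vertices have different indices $j$, so both properties follow from the uniform continuity of $\phi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:torus}]
Let $K\subset\BB(W)$ be a finite subcomplex, possibly empty, of dimension less than $d$. In the given band, choose a narrow sub-band which misses the attaching arcs of $K$. Take $d+1$ parallel copies of the meridian running through it. Apply Lemma~\ref{l:real} to these curves, with the sub-band deleted from the bands and with $E$ the union of the bypasses of $K$. Then apply Lemma~\ref{l:discs} in the shrunken solid torus.

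The boundary of each disc $F_p$ meets $\Gamma$ at most $2q-4$ times, so $F_p$ has at most $q-2$ dividing arcs. But $q-1$ ends of these arcs lie between consecutive rungs. Some arc therefore has both ends there, and it encloses or equals an outermost arc with the same property. By (C3), there is a bypass close to $F_p$ attached along three consecutive rungs. Prolong it vertically down to the original boundary. Since $f$ is constant along the ruling, the result is a vertex $v_p$ of $\BB(W)$.

The assignment $p\mapsto v_p$ is a simplicial map $g\colon CK\to\BB(W)$. For $y\in|K|$, the points $g(y)$ and $\pi(y)$ lie in a common simplex. Hence $\BB(W)$ is non-empty and the inclusion of $K$ is null-homotopic.
\end{proof}

\section{Proof of the theorem and its corollaries}

We shall apply Proposition~\ref{p:cut} to annuli surrounding the edges of a polyhedral decomposition. A \emph{tube} in $V$ is an embedded cylinder $D^2\times[0,1]$ which meets $\partial V$ exactly in its two \emph{feet} $D^2\times\{0,1\}$.

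\begin{definition}
An \emph{angled system} in $V$ consists of the following data.
\begin{itemize}
\item Finitely many disjoint tubes, whose exterior we denote by $H$.
\item Disjoint properly embedded discs in $H$, the \emph{faces}, which cut $H$ into balls, the \emph{cells}. They meet the lateral annulus of each tube in a non-empty family of vertical segments, their \emph{sides}. These segments cut the annulus into \emph{strips}.
\item An angle $\theta_s$ for each strip $s$, with sum $2\pi$ around each tube.
\end{itemize}
We require that
\begin{equation}\label{e:angles}
\sum_{s\text{ crossed by }c}(\pi-\theta_s)>2\pi
\end{equation}
for every simple closed curve $c$ in the boundary of a cell which stays in the faces and strips, crosses at least one strip, and crosses none twice.
\end{definition}

\begin{lemma}\label{l:angled}
Let $V$ be as in Theorem~\ref{t:main}, and not a handlebody. A collar of $\partial V$ contains a system of properly embedded arcs whose exterior $V'$ in $V$ is irreducible and has an angled system.
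\end{lemma}

\begin{proof}
Cut $V$ along discs into balls and other pieces $V_j$ with incompressible boundary. The $V_j$ are irreducible and atoroidal, so each of their boundary components $\Sigma$ has genus at least two. By a theorem of R.~Myers \cite{My}, the collar $\Sigma\times[0,1]$ contains an arc, with ends on $\Sigma=\Sigma\times\{0\}$, whose exterior in the collar is irreducible, has incompressible boundary, and contains no essential annulus or torus.

Let $V'_j$ be the exterior of these arcs in $V_j$. It has the same properties. Indeed, the surfaces $\Sigma\times\{1\}$ are incompressible on both sides and bound no essential annulus on the collar side. An essential sphere, disc, annulus or torus could therefore be made disjoint from them, which is impossible. By W.~Thurston's theorem \cite{Th}, $V'_j$ is hyperbolic with totally geodesic boundary.

By a theorem of S.~Kojima \cite{Ko}, $V'_j$ decomposes into truncated convex polyhedra, all of whose vertices lie beyond infinity. Take thin tubes around the edges, together with the faces and dihedral angles of this decomposition. In such a polyhedron, the exterior dihedral angles are positive, and their sum along any simple cycle of the dual graph exceeds $2\pi$ \cite[Theorem~1]{BB}. A curve $c$ as in the definition gives a closed path in the dual graph without repeated edges, and such a path contains a simple cycle. This proves~\eqref{e:angles}.

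Finally, isotope the arcs off the parts of the collars above the cutting discs, so that they lie in a collar of $\partial V$. Isotope the decompositions so that the cutting discs lie in truncation faces. Gluing back and counting the cutting discs as further faces, we obtain an angled system in $V'$.
\end{proof}

\subsection*{Convex tubes}

Until the proof of Theorem~\ref{t:main}, $V$ is an irreducible manifold with an angled system and with convex boundary. Move the feet so that each meets the dividing set along a diameter. Arrange also that the boundary of each face without sides meets the dividing set. Choose $\zeta$ so that, in the feet, the circles with radius in $J=(\frac12,1)$ are standard. The lateral annuli of the tubes with these radii form a product $S\times J$ as in part~A. Chains cut $V$ into handlebodies.

Fix $\xi\in\SCT(V;\zeta)$. A convex copy of $S$ bounds a union of tubes $N=\bigcup N_i$, and we denote the copy by $N$ too. We write $N<N'$ if $(N,N')$ is a chain. This means that each $N_i$ is an unknotted tube inside $N'_i$, with the same framing. It is an order relation, and its totally ordered tuples are the chains.

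Each $N_i$ is a tight ball. Its lateral annulus therefore has two spanning dividing arcs, and $N_i$ is a standard neighbourhood of a Legendrian arc. Let $n_i(N)$ be minus the twisting of this arc relative to the framing of the tube. We orient the feet so that $n_i(N)$ is an integer. The dividing arcs then make $n_i(N)$ turns. We record three classical facts, writing $n=n_i(N)$ and $n'=n_i(N')$.

\begin{itemize}
\item[(T1)] \emph{If $N<N'$, then $n'\le n$.} Embed $N'_i$ in $\R^3$ as a piece of a standard neighbourhood of the unknot with $\mathrm{tb}=-1$. Replacing the core of $N'_i$ by that of $N_i$ gives an unknot with $\mathrm{tb}=-1+n'-n$, to which Bennequin's inequality applies.
\item[(T2)] \emph{If $n\ge2$, a bypass attached from outside along a vertical line which meets $\Gamma$ minimally lowers $n$ by one.} This is the twist number lemma of \cite{Ho}.
\item[(T3)] \emph{If $N<N'$, each of the two dividing curves of the solid torus $N'_i\setminus N_i$ meets the meridian algebraically $n-n'+1$ times.} The two annuli contribute $n-n'$, and the four corners contribute a quarter turn each, in the same direction. The sign of the last term is forced, since $n'=n-1$ occurs in tight manifolds.
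\end{itemize}

Let $\NN$ be the ordered set of convex copies $N$ with $n_i(N)\ge2$ for all $i$. We identify ordered sets with their complexes of chains. Fix $k$, and put
$$n_*=10(k+2)+2,\qquad \ell(N)=\sum_i\max\bigl(n_i(N),n_*\bigr).$$
The tube $N_i$ is \emph{long} if $n_i(N)>n_*$. Let $\NN_{\le m}$ be the subset where $\ell\le m$.

\begin{proposition}\label{p:uniform}
There is an integer $m$, depending on $k$ but not on $\xi$, such that $\NN_{\le m}$ is $k$-connected.
\end{proposition}

The proof takes three lemmas.

\begin{lemma}\label{l:contr}
The ordered set $\NN$ is contractible.
\end{lemma}

\begin{proof}
Choose a point $p$ near the centre of $D^2$, off the dividing diameter. Let $X$ be the space of systems of framed arcs isotopic, relative to their ends, to the arcs $\{p\}\times[0,1]$. For $N\in\NN$, let $X_N$ be the open set of systems which are framed cores of $N$. A framed arc determines a thin tube up to a contractible choice. So $X$ and the $X_N$ are contractible, by (H) applied in $V$ and in the balls $N_i$. The intersection of the $X_N$ along a chain is the smallest of them. By Lemma~\ref{l:cover}, it suffices to show that for $x\in X$ the set $\NN_x=\{N\mid x\in X_N\}$ is contractible.

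It is not empty. Indeed, $x$ is the core of some convex copy. Near a foot, a tube of this copy is a standard neighbourhood of a vertical Legendrian arc, of which $x$ is a transverse push-off. Stabilizations of one sign do not change the push-off up to transverse isotopy \cite{EH}. We can thus shrink the tube near its foot so as to increase $n_i$ at will, while keeping $x$ as a core.

Given finitely many elements of $\NN_x$, a sufficiently thin convex copy around $x$ is smaller than all of them, and it lies in $\NN$ by (T1). So $\NN_x$ is directed downwards, hence contractible.
\end{proof}

Say that $N\in\NN$ is \emph{prepared} if the following holds on each lateral annulus. The dividing set is vertical near the ends, and is a pair of helices in the middle portion. We draw $k+2$ parallel copies of the boundaries of the faces, with vertical sides avoiding the vertical parts of $\Gamma$. On each long tube, every strip between consecutive sides contains a band, lying in the middle portion, with vertical rulings and $2n_i(N)$ rungs. By (C1), any $N$ becomes prepared after an arbitrarily slight enlargement which does not change the $n_i$.

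Let $H$ be the exterior of a prepared $N$, shrunk by Lemma~\ref{l:real} so that these curves are standard. A \emph{cut} is a disjoint union of between $1$ and $k+2$ convex systems of faces, bounded by some of the parallel copies. It cuts $H$ into balls: the cells, and the products between parallel faces.

\begin{lemma}\label{l:euler}
There is an integer $m$, independent of $\xi$, with the following property. If $N$ is prepared and $\ell(N)>m$, then every cut has a complementary ball $P$ for which $\BB(P)$ is $k$-connected.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\ell\to\infty$. We may assume that the number of systems in the cut and the set of long tubes are constant. Below, $O(1)$ denotes a quantity bounded along the sequence, and strips are those determined by the cut. Select one band in each strip of each long tube, and ignore the others. By Proposition~\ref{p:ball}, there are $O(1)$ irregular rungs.

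\smallskip
\emph{Stacks.} The dividing arcs of the faces have $2n_i+O(1)$ ends on each side along a long tube $N_i$, and $O(1)$ ends elsewhere. With $O(1)$ exceptions near the feet, an arc with both ends on one long side produces an irregular rung. So all but $O(1)$ arcs join two distinct long sides. These arcs fall into $O(1)$ \emph{stacks}, that is, maximal families whose ends are consecutive on both sides.

\smallskip
\emph{Cycles.} Follow the dividing curve of a ball from rung to rung. Call a rung \emph{good} if it is regular and if, in each direction, the curve reaches the next rung through a single arc of a stack, other than its two extreme arcs. Let $p$ be the number of strips. Call a rung \emph{generic} if only good rungs can be reached from it in at most $5p$ moves, where a move goes to the next rung along the curve or to an adjacent rung of the band. All but $O(1)$ rungs are generic.

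Let $\rho_0$ be generic and let $\rho_1,\rho_2,\dots$ be the rungs which follow it. Among $\rho_0,\dots,\rho_p$, choose $\rho_a$ and $\rho_{a+r}$ in the same band with $r>0$ minimal. By regularity, they are two rungs apart and are crossed in the same direction. Going backwards from these two rungs, the curve runs through the same stacks and strips. Hence $\rho_0$ and $\rho_r$ are also two rungs apart in one band, and the itinerary from one to the other is a cyclic sequence $c$ of $r$ distinct strips and $r$ stacks. We call $c$, taken up to rotation and reversal, a \emph{cycle}, and we write $|c|=r$. Closing up the arc in the band represents $c$ by a simple closed curve.

There are $O(1)$ cycles. The number of generic rungs with itinerary $c$ is the same in every strip of $c$, up to $O(1)$; call it $m_c$. For a strip of a long tube $N_i$, the sum of the $m_c$ over the cycles through it is $2n_i+O(1)$. For a stack seen from either side of its face, the corresponding sum is the size of the stack, up to $O(1)$.

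Pass to a subsequence along which the pattern of stacks and cycles is constant, and along which $m_c/\ell\to\mu_c$ and $2n_i/\ell\to\nu_i$. The limits are non-negative, and $\sum\nu_i=2$. They satisfy exact matching equations: the total weight of the cycles through any strip of $N_i$ is $\nu_i$, and the total weights through the two sides of a stack are equal.

\smallskip
\emph{Drifts.} Now fix one term of the sequence. On each long side of a face, number the points of the tube's dividing set by consecutive integers, from bottom to top. The ends of the dividing arcs of the face then receive half-integers. Travel along a cycle, looking at its ball from outside. At each side, use either this numbering or its negative, so that the numbers increase towards the left. Each strip, corner and stack then adds a constant to the number. This constant, its \emph{drift}, does not depend on the direction of travel. The drifts satisfy:
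\begin{itemize}
\item every corner has drift $\eps/2$, for a universal sign $\eps$, by (C2);
\item a stack has opposite drifts on the two sides of its face, since left and right are exchanged;
\item the drifts of the strips around a tube add up to $\pm2$, since the dividing set is a pair of helices;
\item the total drift of a cycle is $\pm2$, by regularity.
\end{itemize}
A cycle $c$ passes $2|c|$ corners. Multiply its total drift by $\mu_c$ and sum over all cycles. The stacks cancel, by the matching equations, and there remains
$$\eps\sum_c\mu_c|c|+\sum_i\pm2\nu_i=\sum_c\pm2\mu_c .$$
Consequently
\begin{equation}\label{e:drift}
\sum_c\mu_c|c|\le2\sum_c\mu_c+2\sum_i\nu_i .
\end{equation}

\smallskip
\emph{Angles.} Give the angle $0$ to the strips between parallel faces. A cycle in a product between parallel faces has $|c|\ge2$, so it satisfies $\sum_{s\in c}(\pi-\theta_s)\ge2\pi$. A cycle in a cell satisfies the strict inequality~\eqref{e:angles}. Some cycle in a cell has positive weight, because some $\nu_i$ is positive. Multiplying by $\mu_c$ and summing, we get
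$$\pi\sum_c\mu_c|c|-2\pi\sum_i\nu_i>2\pi\sum_c\mu_c ,$$
which contradicts~\eqref{e:drift}.
\end{proof}

\begin{lemma}\label{l:link}
If $N\in\NN$ and $\ell(N)>m$, then the ordered set
$$\EE(N)=\{N'\in\NN\mid N'>N,\ \ell(N')<\ell(N)\}$$
is $k$-connected.
\end{lemma}

\begin{proof}
Let $f\colon Q\to\EE(N)$ be a simplicial map from a triangulated sphere of dimension at most $k$, possibly empty. Its image is finite. Replacing $N$ by a slight enlargement, we may therefore assume that $N$ is prepared. Let $H$ be its exterior.

\smallskip
We first show that $\BB(H)$ is $k$-connected. Let $K$ be a finite subcomplex of dimension at most $k$. Shrink $H$, keeping the bypasses of $K$, so that the $k+2$ copies of the boundaries of the faces are standard. Apply Lemma~\ref{l:discs} with $d=k+1$. For each simplex $\tau$ of the subdivided cone $CK$, the systems $F_p$ with $p\in\tau$ form a cut. Let $\BB_\tau\subset\BB(H)$ be the complex of bypasses in the shrunken handlebody which miss this cut. It is the join of the complexes $\BB(P)$ of the complementary balls. By Lemma~\ref{l:euler} one factor is $k$-connected, hence so is $\BB_\tau$.

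Subdivide barycentrically once more, and assign the complex $\BB_{\tau_0}$ to the simplex $\tau_0\subset\dots\subset\tau_r$. This assignment is increasing. By Lemma~\ref{l:discs}, the map $\pi$ sends each simplex contained in $|K|$ into the complex assigned to it. As $CK$ has dimension at most $k+1$, the map $\pi$ extends over $CK$ by induction on skeleta. So the inclusion of $K$ is null-homotopic, as claimed.

\smallskip
For $N'\in\EE(N)$, let $\BB_{N'}\subset\BB(H)$ be the complex of bypasses lying inside $N'$. It is the join of the complexes of the solid tori $N'_i\setminus N_i$. For some long tube, the numbers $n=n_i(N)$ and $n'=n_i(N')$ satisfy $2\le n'\le n-1$. A ruling on this tube meets each dividing curve algebraically $n$ times. By (T3), it can be completed to a meridian by an arc which avoids the middle portion of the inner annulus and meets $\Gamma$ in $2(n'-1)$ points. Since $0<2(n'-1)\le2n-4$, Lemma~\ref{l:torus} shows that $\BB_{N'}$ is contractible.

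For a simplex $\sigma$ of $Q$, let $N^\sigma$ be the largest element of $f(\sigma)$. By induction on skeleta, there is a map $g\colon Q\to\BB(H)$ which sends each $\sigma$ into the $k$-skeleton of $\BB_{N^\sigma}$. It is null-homotopic in some finite subcomplex $L\subset\BB(H)$ of dimension at most $k+1$.

For each simplex $b$ of $L$, let $N^b>N$ be a thin convex neighbourhood of $N\cup b$. Choosing these in order of decreasing dimension, we arrange that $N^b<N^{b'}$ when $b\subsetneq b'$, and that $N^b<N^\sigma$ when $b$ lies in $\BB_{N^\sigma}$. A tube without bypasses keeps its number $n_i$. A tube which receives $j\ge1$ bypasses is long, and $j\le k+2$. For such a tube, Lemma~\ref{l:winding}, (T1) and (T2) give
$$2\le n_i(N)-10j\le n_i(N^b)\le n_i(N)-1 .$$
So $N^b\in\EE(N)$, and $b\mapsto N^b$ defines a map $h\colon|L|\to\EE(N)$.

The composite $h\circ g$ is null-homotopic. Both $h\circ g$ and $f$ send each $\sigma$ into the cone $\{N'\in\EE(N)\mid N'\le N^\sigma\}$. They are therefore homotopic.
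\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:uniform}]
Take $m$ from Lemma~\ref{l:euler}, and let $a>m$. For $N\in\NN_{\le a}$, consider the set $\{N'\in\NN_{\le a-1}\mid N'\ge N\}$. If $\ell(N)<a$, it has a least element. If $\ell(N)=a$, it is $\EE(N)$. In both cases it is $k$-connected. By Quillen's fibre lemma, in the form of \cite{Bj}, the inclusion $\NN_{\le a-1}\to\NN_{\le a}$ induces bijections on homotopy groups up to degree $k$. The same then holds for $\NN_{\le m}\to\NN$, and $\NN$ is contractible by Lemma~\ref{l:contr}.
\end{proof}

\subsection*{Proof of Theorem~\ref{t:main}}

Handlebodies are covered by Corollary~\ref{c:handle}. Consider next an irreducible manifold with an angled system. For each $k$, let $K$ be the complex of all chains of copies of $S$, and let $\GG$ be the finite set of dividing sets with all $n_i\ge2$ and $\ell\le m$. By Proposition~\ref{p:uniform} and Corollary~\ref{c:handle}, the hypotheses of Proposition~\ref{p:cut} hold. So $\SCT$ has finite type.

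In the general case, fix a compact homogeneous collar of $\partial V$ extending $\zeta$. Place in it the arcs of Lemma~\ref{l:angled}, surrounded by convex tubes. Let $X_0\subset\SCT(V;\zeta)$ be the space of structures which agree with the fixed one on the collar. Let $X_1$ be the space of those which agree with it near the union of $\partial V$ and these tubes. The composite
$$X_0\longrightarrow X_1\longrightarrow\SCT(V;\zeta)$$
is a homotopy equivalence. The space $X_1$ is a union of components of the space $\SCT$ of $V'$, which has finite type by the previous case. By (W), so does $\SCT(V;\zeta)$. \qed

\subsection*{Proof of Corollary~\ref{c:group}}

By Gray's theorem, the orbit $\mathcal O$ of $\xi$ under $\DD(V,\partial V)$ is a union of components of $\SCT(V;\zeta)$, and there is a homotopy fibration
$$\mathcal O\longrightarrow B\DD(V,\partial V;\xi)\longrightarrow B\DD(V,\partial V).$$
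The fibre has finite type by Theorem~\ref{t:main}, and the base is equivalent to a finite complex by \cite{HM}. So the total space has finite type, and its fundamental group $\pi_0\DD(V,\partial V;\xi)$ is finitely presented. Since $\pi_1\DD(V,\partial V)$ is trivial, the subgroup of smoothly trivial classes is isomorphic to $\pi_1(\SCT(V;\zeta),\xi)$, which is finitely presented too. \qed

\subsection*{Proof of Corollary~\ref{c:graph}}

The exterior $V$ of $N$ is irreducible, because the graph is connected. The group of contact transformations of $S^3$ is equivalent to $\mathrm U(2)$ \cite{EM}. It fibres over the given component of the space of embeddings, with fibre $\DD(V,\partial V;\xi)$. Up to homotopy, this component is thus the total space of a fibration over $B\DD(V,\partial V;\xi)$ with fibre $\mathrm U(2)$. It has finite type by Corollary~\ref{c:group}. \qed

\end{document}
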